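\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[title]{appendix}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
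\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Rost nilpotence fails for threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that the Rost nilpotence principle is false in dimension three. Let $k$ be an infinite finitely generated field or a non-archimedean local field, and let $E/k$ be any separable quadratic extension. We write down a conic bundle threefold over $k$, rational over $E$, whose integral Chow motive has a nonzero summand that vanishes over $E$. We also prove that, for threefolds fibred in geometrically rational surfaces in characteristic $0$, the principle can fail at a prime $\ell$ if and only if $\ell\leq 5$.
\end{abstract}

\section*{Introduction}

\noindent Write $M(X)$ for the integral Chow motive of a smooth projective variety $X$ over a field $k$. One says that $X$ satisfies the {\em Rost nilpotence principle} if, whatever the extension $E/k$, every element of
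\[ \ker\{\End(M(X))\to\End(M(X_E))\} \]
is nilpotent. In that case no nonzero summand of $M(X)$ is killed by a field extension. The principle was established by Rost for quadrics \cite{R2} and by Chernousov, Gille and Merkurjev for projective homogeneous varieties \cite{CGM}. For surfaces it is due to Gille \cite{G1,G2} in the geometrically rational case and in characteristic $0$ (see also Rosenschon and Sawant \cite{RS}), and to Diaz over all perfect fields \cite[Cor.~2.5]{D}.

For threefolds, the results have required a further hypothesis. In characteristic $0$, Gille treated threefolds birational to toric models \cite{G3}, and Rosenschon and Sawant birationally ruled ones \cite{RS}. Diaz proved the principle over a perfect field whenever $CH_0(X)$ is universally supported in dimension $\leq2$ \cite[Cor.~2.10]{D}. Since then, Kok and Zhou have given a criterion in terms of refined unramified cohomology \cite{KZ}. Kumallagov \cite{Ku} has added a uniform exponent to Diaz's theorem in characteristic $0$, and records the principle as open from dimension three on. The closest negative result in print is due to Ottem \cite{O}, who constructs a complex threefold with a cohomological but no Chow decomposition of the diagonal. As Voisin observed \cite[Prop.~3.1]{O}, this threefold carries a nonzero homologically trivial idempotent. Being defined over $\CC$, that idempotent is not killed by any field extension.

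The purpose of this paper is to show that the hypothesis in Diaz's theorem cannot be removed, and cannot even be replaced by the same hypothesis over $\overline k$.

\begin{Thm}[see Theorem \ref{main}]\label{A} Let $E/k$ be a separable quadratic extension. Suppose that some nontrivial non-archimedean absolute value on $k$ has only one extension to $E$. Then there is a smooth projective threefold $X$ over $k$, with $X(k)\neq\emptyset$ and $X_E$ rational, such that
\[ M(X)=T\oplus N,\qquad T \text{ is Artin--Tate},\qquad N\neq0,\qquad N_E=0. \]
\end{Thm}

\noindent The characteristic is arbitrary. The hypothesis holds for every separable quadratic $E/k$ if $k$ is a non-archimedean local field, an infinite finitely generated field, or the perfect closure of the latter (Lemma \ref{anc}). By the theorem for surfaces, the dimension is the smallest possible over a perfect field. For $\Q(i)/\Q$ one can take a smooth projective model of
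\begin{equation}\label{explicit} x^2+y^2=v(v-1)\Big(v-\frac{(17-6u)(u^2+81)}{80\,(u^2-6u+18)}\Big), \end{equation}
and $N$ is then detected by the difference of two rational points.

A correspondence killed by a field extension is torsion, so the principle can be studied one prime at a time. Say that it {\em fails at $\ell$} for $X$ if such a correspondence can be $\ell$-primary without being nilpotent. Theorem \ref{A} concerns $\ell=2$, and its threefolds are fibred in geometrically rational surfaces. For this class we determine all the primes that occur.

\begin{Thm}[=Theorem \ref{odd}]\label{B} Consider smooth projective threefolds, over fields of characteristic $0$, that admit a morphism to a curve with geometrically rational generic fibre. The Rost nilpotence principle fails at $\ell$ for one of them if and only if $\ell\in\{2,3,5\}$.
\end{Thm}

\noindent We do not decide whether the principle can fail at a prime $\ell\geq7$ for other threefolds, nor whether it holds for threefolds over $\mathbb R$ or over a finite field.

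The threefolds of Theorem \ref{A} are conic bundles of the kind studied by Benoist and Wittenberg \cite{BW} and by Benoist and Pirutka \cite{BP}. We arrange that $M(X_E)$ is a sum of Tate motives, that its Chow groups are permutation modules, and that all invariant classes come from $k$. A Galois-equivariant form of Voisin's observation then produces $N$. To see that $N\neq0$, we view $X$ as a family of Ch\^atelet surfaces over the $u$-line. Their classical Brauer class $(E,v)$ ramifies on $X$. However, evaluating it only on the part of a zero-cycle that lies over a suitable non-archimedean disc still respects rational equivalence. This is a variant of the degeneration method of Voisin \cite{V} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}, in the form due to Schreieder \cite{Sch}. We prove it with a version of Kato's residue map \cite{Ka}. For $\ell=3,5$ we use del Pezzo surfaces of degree one, and a double cover that degenerates into two components, in the spirit of Pavic and Schreieder \cite{PS}.

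\subsection*{Conventions}
Chow groups have integral coefficients, and $A_0\subset CH_0$ is the subgroup of classes of degree $0$. Motives are covariant and $CH_i(M)=\Hom(\Z(i),M)$. An Artin--Tate motive is a finite sum of motives $M(Z)(i)$ with $Z$ finite \'etale over $k$.

From now on $E/k$ is a cyclic extension of prime degree $\ell$, with group $G=\langle\sigma\rangle$ and norm $\Nm$. For a field $L\supset k$ we set
\[ E_L=E\otimes_kL,\qquad Q(L)=L^*/\Nm(E_L^*), \]
and we call an element of $L^*$ a {\em norm} if it is trivial in $Q(L)$. The transfer of a finite extension $L'/L$ is written $N_{L'/L}$; it induces a map $Q(L')\to Q(L)$. For a $G$-module $\Lambda$ we put $\widehat H^0(\Lambda)=\Lambda^G/(\sum_j\sigma^j)\Lambda$. Absolute values are nontrivial and non-archimedean, and $\m_L=\{x\in L:|x|<1\}$.

\section{Preliminaries}

\subsection{Artin--Tate summands}

\begin{Lem}\label{split} Let $\ell=2$ and let $X$ be a smooth projective geometrically integral threefold over $k$. Suppose that
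\begin{enumerate}[label=(\alph*)]
\item $M(X_E)$ is a finite sum of Tate motives;
\item $H^1(G,\Pic X_E)=0$;
\item $CH_i(X)\to CH_i(X_E)^G$ is surjective for all $i$.
\end{enumerate}
Then $M(X)=T\oplus N$, where $T$ is Artin--Tate, $N_E=0$, and $CH_0(N_K)=A_0(X_K)$ for every extension $K/k$.
\end{Lem}
\begin{proof} By (a), the groups $CH_i(X_E)$ are lattices and the intersection pairing identifies $CH^i(X_E)$ with the dual of $CH_i(X_E)$. Every $G$-lattice is a sum of copies of $\Z$, $\Z[G]$ and the sign lattice $\Z^-$, and $H^1(G,\Z^-)\neq0$. So by (b) and duality, each $CH_i(X_E)$ has a basis permuted by $G$. Let $Z_i$ be the finite \'etale $k$-scheme attached to this $G$-set, and put $T=\bigoplus_iM(Z_i)(i)$.

An orbit of length two in the basis defines a morphism $M(\Spec E)(i)\to M(X)$. By (c), a fixed basis vector lifts to a morphism $\Z(i)\to M(X)$. Together these give $s:T\to M(X)$. The dual bases give $r:M(X)\to T$ in the same way, and $r_E$ and $s_E$ are inverse isomorphisms. The map $\End(T)\to\End(T_E)$ is injective, since $\End(T)=\bigoplus_iCH^0(Z_i\times Z_i)$. Hence $rs=\mathrm{id}_T$, and the complement $N$ of $T$ vanishes over $E$. Finally $CH_0(T_K)=\Z$, and $r$ induces the degree on $CH_0(X_K)$ up to sign.
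\end{proof}

\subsection{Conic bundles split by a quadratic extension}

\noindent Let $\ell=2$. Let $S$ be obtained from $\PP^1_k\times\PP^1_k$ by successively blowing up closed points, of which $2n-4$ have residue field $k$ and the others have residue field $E$. Then $\Lambda_S=\Pic S_E$ is a permutation lattice, its invariants come from $\Pic S$, and $\widehat H^0(\Lambda_S)\cong(\Z/2)^{2n-2}$.

Let $\cL$ be a line bundle on $S$. Let $b$ be a section of $\cL^{\otimes2}$ whose zero scheme is a disjoint union $B=B_1\sqcup\dots\sqcup B_n$ of copies of $\PP^1_k$. In the bundle of lines in $(E\otimes_k\cL)\oplus\cO_S$, consider the conic bundle
\begin{equation}\label{conic} \pi:X=\{\Nm(\xi)=bz^2\}\to S. \end{equation}

\begin{Prop}\label{bundle} Suppose that $B_1,\dots,B_{n-1}$ are linearly independent in $\widehat H^0(\Lambda_S)$. Then $X$ is smooth, $X(k)\neq\emptyset$, $X_E$ is rational, and $X$ satisfies the hypotheses of Lemma \ref{split}.
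\end{Prop}
\begin{proof} Over $E$ the equation reads $\xi_1\xi_2=bz^2$, and $\sigma$ exchanges $\xi_1$ and $\xi_2$. The map $[\xi_1:z]=[bz:\xi_2]$ exhibits $X_E$ as the blow-up of the $\PP^1$-bundle $\PP(\cL\oplus\cO)_E$ along the curve $\{\xi_1=b=0\}\cong B_E$. So $X_E$ is smooth and rational, and (a) holds. Moreover
\[ \Lambda_X:=\Pic X_E=\pi^*\Lambda_S\oplus\Z H\oplus\Z D_1\oplus\dots\oplus\Z D_n, \]
where $H=\{z=\xi_2=0\}$ and $D_i$ is the component $\xi_1=0$ of $\pi^{-1}(B_i)_E$. We have
\begin{equation}\label{rel} D_i+\sigma D_i=\pi^*B_i,\qquad \sigma H-H+\textstyle\sum_iD_i\sim\pi^*\cL, \end{equation}
the second relation being given by the divisor of $\xi_1/z$. Therefore $\Lambda_X/\pi^*\Lambda_S$ has the basis $H,\sigma H,D_1,\dots,D_{n-1}$, and is isomorphic to $\Z[G]\oplus(\Z^-)^{n-1}$. As $H^1(G,\Lambda_S)=0$, we obtain an exact sequence
\[ 0\to H^1(G,\Lambda_X)\to(\Z/2)^{n-1}\to\widehat H^0(\Lambda_S)\to\widehat H^0(\Lambda_X)\to0, \]
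whose middle map sends $D_i$ to $B_i$. This map is injective by assumption. So (b) holds, and $\widehat H^0(\Lambda_X)$ has dimension $n-1$.

It remains to check (c). A class $x+\sigma x$ comes from $X$, namely from the push-forward of $x$. So it suffices to generate $\widehat H^0(CH_i(X_E))$ by classes defined over $k$. For divisors this follows from the exact sequence. The lattice $CH_1(X_E)$ is dual to the permutation lattice $\Lambda_X$, so its $\widehat H^0$ also has dimension $n-1$. The curves $C_i=\{\xi=0\}\cap\pi^{-1}(B_i)$ are defined over $k$ and map isomorphically to the $B_i$. Applying $\pi_*$, we see that $C_1,\dots,C_{n-1}$ are independent in $\widehat H^0(CH_1(X_E))$, so they form a basis. These curves also provide rational points, which settles $i=0$. The case $i=3$ is clear.
\end{proof}

\subsection{Normed line bundles}

\noindent For a closed point $x$ of a regular curve, the tame symbol is
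\[ \partial_x\{f,g\}=(-1)^{mn}(f^n/g^m)(x),\qquad m=\ord_xf,\quad n=\ord_xg. \]
We use the following standard properties of Milnor $K$-theory (see \cite[Ch.~7]{GS} and \cite[\S\S1--2]{R1}), extended additively to finite products of fields.
\begin{enumerate}[label=(K\arabic*)]
\item Transfers are transitive and satisfy the projection formula.
\item If $F'/F$ is finite and $\Omega/F$ is arbitrary, then $N_{F'/F}(b)_\Omega=\sum_ie_iN_{\Omega_i/\Omega}(b_{\Omega_i})$. Here the $\Omega_i$ are the residue fields of $F'\otimes_F\Omega$ and the $e_i$ are their multiplicities.
\item For a finite morphism of regular curves, $\partial_y\circ N=\prod_{x\mapsto y}N_{\kappa(x)/\kappa(y)}\circ\partial_x$.
\item On a regular proper curve over a field $K$, one has $\prod_xN_{K(x)/K}\circ\partial_x=1$.
\end{enumerate}

\begin{Def} A {\em normed line bundle} on a $k$-scheme $Y$ is a pair $\nu=(\cR,\tau)$ consisting of a line bundle $\cR$ on $Y_E$ and an isomorphism $\tau:\Nm(\cR)\to\cO_Y$. For a field $L$ and a point $y\in Y(L)$, choose a generator $e$ of the $E_L$-module $y^*\cR$. The class $\nu(y)\in Q(L)$ of $\tau(\Nm e)$ does not depend on $e$.
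\end{Def}

\noindent Since $Y_E\to Y$ is finite, $\cR$ has a generator Zariski locally on $Y$. So $y\mapsto\nu(y)$ is locally given by the values of a unit. If $Y$ is of finite type over a field $K\supset k$, we evaluate $\nu$ on zero-cycles by
\[ \nu\Big(\sum n_y\,y\Big)=\prod N_{K(y)/K}(\nu(y))^{n_y}\in Q(K). \]

\begin{Lem}\label{tame} Let $\nu$ be a normed line bundle on a regular integral curve over $K$ with function field $F$, and let $f\in F^*$ represent its value at the generic point. For every closed point $x$ and every $g\in F^*$,
\[ \partial_x\{f,g\}=\nu(x)^{\ord_xg}\quad\text{in }Q(K(x)). \]
Consequently, a normed line bundle on a proper $K$-scheme $Y$ defines a homomorphism $CH_0(Y)\to Q(K)$.
\end{Lem}
\begin{proof} We have $f=f_x\Nm(h)$, where $h\in E_F^*$ and $f_x$ is a unit at $x$ whose value represents $\nu(x)$. By (K1) and (K3), $\partial_x\{\Nm h,g\}$ is a norm. This proves the formula. The last assertion follows from (K4), applied to the normalizations of the curves in $Y$.
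\end{proof}

\subsection{A reciprocity law over a disc}

\noindent Let $\ell=2$. Call a complete valued field $K\supset k$ {\em admissible} if $E_K$ is a field containing an element $\omega$ of trace $1$ with $|\omega|\leq1$. Since $\Nm(1+x\omega)=1+x+\Nm(\omega)x^2$, Hensel's lemma then shows:
\begin{equation}\label{hensel} 1+\m_L\text{ consists of norms, for every complete valued extension }L/K. \end{equation}
Fix an admissible $K$. Let $\DD$ be the set of closed points $y$ of $\A^1_K=\Spec K[u]$ with $|u(y)|\leq1$. Let $\Omega$ be the completion of $K(u)$ for the Gauss norm $|\sum a_iu^i|=\max|a_i|$. Then $E_\Omega$ is a field, namely the Gauss completion of $E_K(u)$. Define
\[ \rho:K_2(K(u))\to K^*,\qquad\rho(b)=\prod_{y\in\DD}N_{K(y)/K}(\partial_yb). \]

\begin{Lem}\label{residue} If the image of $b$ in $K_2(\Omega)$ is a transfer from $K_2(E_\Omega)$, then $\rho(b)$ is a norm.
\end{Lem}
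\begin{proof} We first show that $\rho\{f,g\}\in1+\m_K$ whenever $f,g\in K(u)^*$ and $|f-1|<1$. We may compute over $\overline K$, where $\rho$ is the product of the $\partial_c$ with $|c|\leq1$. Write
\[ f=A\prod_i(u-c_i)^{m_i}\prod_j(1-u/d_j)^{m'_j},\qquad|c_i|\leq1<|d_j|, \]
and put $m=\sum m_i$. Let $A'$ and $n$ be the corresponding constant and integer for $g$. A factor $1-u/d_j$, of $f$ or of $g$, takes values in $1+\m$ on the disc, so it contributes an element of $1+\m$. Once these factors are removed, the only zero or pole outside the disc is $\infty$. Hence (K4) gives
\[ \rho\{f,g\}\equiv(-1)^{mn}A^nA'^{-m}\pmod{1+\m}. \]
If $|f-1|<1$, then $|A|=1$ and the reduction $\bar A\prod(u-\bar c_i)^{m_i}$ of $f$ equals $1$. So $m=0$ and $A\in1+\m$, as required.

Since $K(u)$ is dense in $\Omega$, we have $\Omega^*=K(u)^*(1+\m_\Omega)$. By the above, antisymmetry and (\ref{hensel}), the map $(f,g)\mapsto\rho\{f,g\}$ extends to a locally constant bimultiplicative pairing $\Omega^*\times\Omega^*\to Q(K)$. By density it satisfies the Steinberg relation. So it defines $\widehat\rho:K_2(\Omega)\to Q(K)$, and we must show that $\widehat\rho$ kills transfers.

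Any $x,y\in E_\Omega\setminus\Omega$ satisfy $ax+a'y\in\{0,1\}$ for some $a,a'\in\Omega^*$, and then $\{ax,a'y\}=0$. Thus, as in \cite{BT}, the group $K_2(E_\Omega)$ is generated by symbols $\{h,g\}$ with $g\in\Omega^*$. The transfer of such a symbol is $\{\Nm h,g\}$. To evaluate $\widehat\rho$ on it we may assume, by density, that $h\in E_K(u)$ and $g\in K(u)$. Then each $\partial_y\{\Nm h,g\}$ is a norm by (K1) and (K3).
\end{proof}

\begin{Prop}\label{disc} Let $Y$ be a proper $K$-scheme with a morphism $u:Y\to\PP^1_K$. Let $Y'\subset Y$ be the preimage of a Zariski open set containing $\DD$, and let $\nu$ be a normed line bundle on $Y'$. Suppose that $\nu(y)=1$ for every complete valued extension $L/K$ and every $y\in Y'(L)$ with $|u(y)|=1$. Then
\[ \Theta\Big(\sum n_y\,y\Big)=\prod_{u(y)\in\DD}N_{K(y)/K}(\nu(y))^{n_y} \]
defines a homomorphism $\Theta:CH_0(Y)\to Q(K)$.
\end{Prop}
\begin{proof} Let $C$ be the normalization of an integral curve in $Y$, let $F=K(C)$ and let $g\in F^*$. We show that $\Theta(\dv g)=1$. If $u(C)$ is a point outside $\DD$, this is obvious. If it is a point of $\DD$, this is Lemma \ref{tame}.

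Otherwise $C\to\PP^1_K$ is finite. Let $f\in F^*$ represent the value of $\nu$ at the generic point of $C$, and put $b=N_{F/K(u)}\{f,g\}$. By Lemma \ref{tame} and (K3), $\Theta(\dv g)$ is the class of $\rho(b)$. Each residue field $\Omega_i$ of $F\otimes_{K(u)}\Omega$ is a complete valued extension of $K$ in which $|u|=1$. By hypothesis $f$ is a norm in $\Omega_i$, so $\{f,g\}_{\Omega_i}$ is a transfer from $E_{\Omega_i}$. By (K2) and (K1), $b_\Omega$ is a transfer from $E_\Omega$, and Lemma \ref{residue} applies.
\end{proof}

\section{Rost nilpotence principle}

\subsection{Main result}

\noindent In this subsection $\ell=2$, and $k$ carries an absolute value with a unique extension to $E$. In particular $\sigma$ is an isometry. For $\alpha\in E$ put $q_\alpha(u)=(u-\alpha)(u-\sigma\alpha)\in k[u]$.

\begin{Lem}\label{lambda} There exist $\alpha,\beta,\theta\in E\setminus k$ and $c,\varepsilon\in k^*$ with
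\[ |\alpha|<|\beta|<1,\qquad|c-1|<1,\qquad|\varepsilon|<1, \]
such that $\lambda(u)=(c-\varepsilon u)\,q_\alpha(u)/q_\beta(u)$ satisfies $\lambda(\theta)=1$.
\end{Lem}
\begin{proof} Choose $\theta\in E\setminus k$ of trace $1$, so that $\theta$ and $\sigma\theta$ are linearly independent over $k$. For $t\in k$ with $0<|t|<1$, put $\beta=t\theta$ and $\alpha=t^2\theta$. Define $c,\varepsilon\in k$ by
\[ c-\varepsilon\theta=\frac{q_\beta(\theta)}{q_\alpha(\theta)}=\frac{\theta-t\,\sigma\theta}{(1+t)(\theta-t^2\sigma\theta)}. \]
The right side is not in $k$, because $t\neq t^2$. So $\varepsilon\neq0$. Moreover $c$ and $\varepsilon$ are rational functions of $t$ over $k$, with values $1$ and $0$ at $t=0$. Any sufficiently small $t$ will therefore do.
\end{proof}

\begin{Thm}\label{main} Let $\lambda$ be any function as in Lemma \ref{lambda}. The threefold
\begin{equation}\label{eq} X^\circ:\qquad\Nm(\xi)=v(v-1)(v-\lambda(u))\neq0,\qquad q_\beta(u)\neq0, \end{equation}
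in $R_{E/k}\A^1\times\A^2$ has a smooth projective compactification $X$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item $X(k)\neq\emptyset$ and $X_E$ is rational;
\item $M(X)=T\oplus N$, with $T$ Artin--Tate, $N_E=0$ and $CH_0(N_K)=A_0(X_K)$ for all $K/k$;
\item $A_0(X_K)\neq0$ for some $K/k$.
\end{enumerate}
Hence the projector onto $N$ is a nonzero idempotent of $CH^3(X\times X)$ that vanishes over $E$.
\end{Thm}
\begin{proof} {\em Step 1: the model.} The map $\lambda:\PP^1\to\PP^1$ has degree $3$. Its fibres over $0$, $1$ and $\infty$ contain the closed points defined by $\alpha$, $\theta$ and $\beta$, which have residue field $E$. So each of these fibres is reduced and has one further point, which is rational. Over $0$ this point is $c/\varepsilon$, and over $\infty$ it is $\infty$. In $\PP^1\times\PP^1$, with coordinates $(u,v)$, consider the curves
\[ B_1:v=0,\quad B_2:v=1,\quad B_3:v=\infty,\quad B_4:v=\lambda(u),\quad B_5:u=\infty. \]
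The function $b=v(v-1)(v-\lambda)q_\beta$ has divisor $B_1+B_2+B_4-3B_3-3B_5$. The curves $B_3,B_4,B_5$ pass through $(\infty,\infty)$ with distinct tangents. Blow up this point and call the exceptional curve $B_6$. The order of $b$ along $B_6$ is $-5$.

The six curves now have simple normal crossings. Three of the crossings have residue field $E$, namely $(\alpha,0)$, $(\theta,1)$ and $(\beta,\infty)$. The other seven are rational. There is one on $B_i\cap B_j$ for each of the pairs
\begin{equation}\label{graph} ij=14,\ 24,\ 15,\ 25,\ 36,\ 46,\ 56. \end{equation}
Let $S$ be the blow-up of all ten crossings. As $b$ has odd order along each $B_i$, it has even order along the new exceptional curves. So on $S$ we have $\dv b=B_1+\dots+B_6-2D$ for some divisor $D$, and the $B_i$ are disjoint copies of $\PP^1_k$. We regard $b$ as a section of $\cO(D)^{\otimes2}$ and let $X$ be the conic bundle (\ref{conic}). Multiplying $\xi$ by $u-\beta$ embeds $X^\circ$ in $X$ as an open subset.

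We have blown up $8=2\cdot6-4$ rational points. Suppose that $\sum_{i\in I}B_i=0$ in $\widehat H^0(\Lambda_S)$. Then this sum has even intersection with every invariant class, in particular with the exceptional curves over the seven rational crossings. So each pair in (\ref{graph}) is contained in $I$ or disjoint from $I$. These pairs are the edges of a connected graph on $\{1,\dots,6\}$, so $I$ is empty or everything. Thus $B_1,\dots,B_5$ are independent, and Proposition \ref{bundle} and Lemma \ref{split} give (a) and (b).

\smallskip
{\em Step 2: an invariant of zero-cycles.} Let $X'\subset X$ be the open set where $u\neq c/\varepsilon,\infty$. On the corresponding part of $S$, the divisor of $v$ is supported on $B_1$, $B_3$ and the exceptional curves over $(\alpha,0)$ and $(\beta,\infty)$. Each of these exceptional curves splits into two conjugate curves over $E$. Together with the first relation in (\ref{rel}), this shows that $\dv v=Z+\sigma Z$ on $X'_E$, for a divisor $Z$ that does not meet $X^\circ_E$. Multiplication by $v$ trivializes $\Nm\cO(Z)$. We obtain a normed line bundle $\nu$ on $X'$, whose value at a point $y$ of $X^\circ\cap X'$ is the class of $v(y)$.

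Let $K$ be an admissible field whose absolute value extends that of $k$. We check the hypothesis of Proposition \ref{disc} for $X_K$. Note that $c/\varepsilon\notin\DD$. Let $L/K$ be a complete valued extension and let $y\in X'(L)$ satisfy $|u(y)|=1$. By (\ref{hensel}), $\nu$ is locally constant on $X'(L)$. Since $X$ is smooth, $X^\circ(L)$ is dense in $X(L)$ by the implicit function theorem. So we may assume that $y=(\xi,u,v)\in X^\circ(L)$. The inequalities of Lemma \ref{lambda} give $|\lambda(u)-1|<1$. If $|v-1|<1$, then $v$ is a norm by (\ref{hensel}). If $|v-1|\geq1$, then $(v-\lambda(u))/(v-1)\in1+\m_L$, and
\[ v=\Nm\Big(\frac{\xi}{v-1}\Big)\cdot\frac{v-1}{v-\lambda(u)} \]
is again a norm. So we have a homomorphism $\Theta:CH_0(X_K)\to Q(K)$.

Let $y_\infty$ be a rational point of $X$ over $B_5$, for instance one with $\xi=0$. Then $\Theta(y_\infty)=1$. Consequently,
\begin{equation}\label{criterion} y-y_\infty\neq0\text{ in }A_0(X_K)\quad\text{if }y\in X^\circ(K),\ u(y)=0\text{ and }v(y)\text{ is not a norm.} \end{equation}

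\smallskip
{\em Step 3: a field with such a point.} Let $K'$ be the completion of the rational function field $E(w,w')$ for the Gauss norm. Extend $\sigma$ to an isometric involution of $K'$ by exchanging $w$ and $w'$, and let $K$ be the fixed field. Then $K$ is complete and $E_K=K'$. The element $\omega=w/(w+w')$ shows that $K$ is admissible.

Put $v=1+ww'\in K$. Suppose that $v=h\,\sigma h$ with $h\in K'$. Then $|h|=1$, and $1+ww'=\bar h\,\sigma\bar h$ in the residue field $\kappa(w,w')$ of $K'$, where $\kappa$ is the residue field of $E$. The polynomial $1+ww'$ is irreducible and $\sigma$-invariant, so it divides $\bar h\,\sigma\bar h$ to even order. This is a contradiction, so $v$ is not a norm. On the other hand $|\lambda(0)|=|\alpha/\beta|^2<1=|v|$, so
\[ v(v-1)(v-\lambda(0))=\Nm(vw)\,(1-\lambda(0)/v) \]
is a norm by (\ref{hensel}). Thus $X^\circ$ has a $K$-point over $(0,v)$, and (\ref{criterion}) proves (c).
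\end{proof}

\begin{Ex} Take $E/k=\Q(i)/\Q$ with the $3$-adic absolute value, and
\[ \alpha=9i,\quad\beta=3+3i,\quad\theta=i,\quad c-\varepsilon u=(17-6u)/80. \]
Since $q_\alpha(i)=80$ and $q_\beta(i)=17-6i$, the conditions of Lemma \ref{lambda} hold, and (\ref{eq}) becomes (\ref{explicit}). This equation has the solution $(x,y,u,v)=(69/20,\,3/5,\,0,\,3)$. The field $\Q_3$ is admissible, with $\omega=1/2$, and $3$ is not a norm from $\Q_3(i)$. By (\ref{criterion}), the difference of this point and $y_\infty$ is a nonzero element of $CH_0(N)$, already over $\Q$.
\end{Ex}

\begin{Cor} Let $k$ be a number field, a finite extension of $\Q_p$, or the perfect closure of any infinite finitely generated field. The Rost nilpotence principle holds for all smooth projective varieties of dimension $d$ over $k$ if and only if $d\leq2$.
\end{Cor}
\begin{proof} The case $d\leq2$ follows from \cite[Cor.~2.5]{D}. For $d\geq3$, Theorem \ref{main} applies by Lemma \ref{anc}, and $N$ is a summand of $M(X\times\PP^{d-3})$.
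\end{proof}

\begin{Rem} By a transfer argument, $\End(N)$ is a nonzero vector space over $\Z/2$. So $N$ remains a counterexample with coefficients in any commutative ring in which $2$ is not invertible, such as $\Z/2$.
\end{Rem}

\subsection{Odd torsion}

\noindent In this subsection all fields have characteristic $0$. For odd $\ell$ we need a different source of correspondences that vanish over $E$.

\begin{Lem}\label{gamma} Let $X$ be a smooth projective geometrically integral threefold over $k$, with a morphism $f:X\to\PP^1$ and an involution $\iota$ covering an involution of $\PP^1$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $f$ is smooth outside a finite set $\Sigma\subset\PP^1$ of points whose residue fields contain $E$;
\item the generic fibre of $f_E$ is a blow-up of $\PP^2$ in rational points, and $\iota$ acts trivially on its Chow groups.
\end{enumerate}
Then there is $\gamma\in CH^3(X\times X)$ with $\gamma_E=0$ that acts as $2(1-\iota)$ on $A_0(X_K)$ for all $K/k$.
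\end{Lem}
\begin{proof} Let $H$ be the class of a fibre. Let $I\subset CH^3(X_E\times X_E)$ be the $G$-stable subgroup generated by the products $(xH)\times y$ and $x\times(yH)$, with $x,y\in CH^*(X_E)$. By (b), $\iota x-x$ is supported on finitely many fibres. So $\iota$ fixes $xH$, and
\begin{equation}\label{kill} (1-\iota)\circ I\circ(1-\iota)=0. \end{equation}
Let $Z=X_E\times_{\PP^1}X_E$, a divisor of class $H\times1+1\times H$ in $X_E\times X_E$. The two pull-backs of $\cO(H)$ agree on $Z$. Hence a correspondence supported on $Z$, as well as its transpose, commutes with multiplication by $H$. Composition with it, on either side, therefore preserves $I$.

By (b), the diagonal of the generic fibre is a sum of products $x_i\times y_i$. Extend $x_i$ and $y_i$ to $X_E$. By localization on $Z$, the class $\Delta-\sum_iZ\cdot(x_i\times y_i)$ is a sum of classes supported on closed fibres $X_s\times_sX_s$ of $Z\to\PP^1_E$. Suppose that $s\notin\Sigma_E$. Then $X_s$ is a smooth geometrically rational surface, and by specialization $\Pic X_E$ maps onto its geometric Picard group. So the image of $CH_3(X_s\times_sX_s)$ consists of classes $\deg(s)\,(DH\times H+H\times D'H)$ with $D,D'\in\Pic X_E$, and it lies in $I$.

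By (a), $\Sigma_E$ is a disjoint union of sets $\sigma^j\Sigma_0$ with $j\in\Z/\ell$. We conclude that
\[ \Delta\equiv\textstyle\sum_j\Phi_j\pmod I, \]
with $\Phi_j$ supported on the part of $Z$ over $\sigma^j\Sigma_0$. Applying $\sigma$ gives $\Delta\equiv\sum_j\sigma\Phi_j$ as well. Correspondences supported over disjoint subsets of $\PP^1_E$ compose to zero, so
\[ \Phi_{j+1}\equiv\Phi_{j+1}\circ\sigma\Phi_j\equiv\sigma\Phi_j\pmod I. \]
Let $\Psi\in CH^3(X\times X)$ be the push-forward of $\Phi_0$. Then $\Psi_E=\sum_j\sigma^j\Phi_0\equiv\Delta$. By (\ref{kill}), the correspondence
\[ \gamma=(1-\iota)\circ(\Delta-\Psi)\circ(1-\iota) \]
vanishes over $E$. The action of $\Psi$ on $A_0(X_K)$ factors through the degree zero part of $CH_0(X\times_kE_K)$, which vanishes because $X_E$ is rational. So $\gamma$ acts as $(1-\iota)^2=2(1-\iota)$.
\end{proof}

\noindent To make $\iota$ act nontrivially, we need a family in which one fibre does not carry all zero-cycles. The last step of the next proof exploits the link, found by Bogomolov and Prokhorov \cite{BoP}, between the cohomology of the Picard group of a rational $G$-surface and the Jacobian of its fixed curve.

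\begin{Lem}\label{pencil} Let $\ell\in\{3,5\}$, $k_0=\CC(a)$ and $E_0=\CC(a^{1/\ell})$. There is a smooth projective morphism $Y\to U$, where $U\subset\PP^1_{k_0}$ is open and contains $0$ and $\infty$, such that
\begin{enumerate}[label=(\alph*)]
\item the residue fields of the points of $\PP^1\setminus U$ contain $E_0$;
\item the generic fibre of $Y_{E_0}\to U_{E_0}$ is a blow-up of $\PP^2$ in eight rational points;
\item for some field $K_0\supset k_0$, the fibre $(Y_\infty)_{K_0}$ carries a zero-cycle $\delta$ of degree $0$ that is nonzero in $CH_0((Y\setminus Y_0)_{K_0})$.
\end{enumerate}
\end{Lem}
\begin{proof} {\em Step 1: the $E_8$ family.} Let $\Lambda$ be the root lattice of type $E_8$ and $W$ its Weyl group. Let $\h=\Lambda\otimes\CC$, and let $\h^\circ$ be the complement of the root hyperplanes. We use the following description of the versal deformation of the $E_8$ singularity (see \cite{Sl}, and \cite{Sh} for explicit formulas). The ring $\CC[\h]^W$ has homogeneous generators $p_i$, $q_i$ $(0\leq i\leq3)$, of degrees $20-6i$ and $30-6i$, such that the surfaces
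\[ y^2=x^3+z^5+x\sum_ip_i(h)z^i+\sum_iq_i(h)z^i,\qquad h\in\h^\circ, \]
completed in $\PP(1,1,2,3)$, form a smooth family of del Pezzo surfaces of degree $1$. Moreover, the orthogonal complements of the canonical class in their Picard groups form the constant local system $\Lambda$, compatibly with the action of $W$ on the coordinate $h$.

Divide by the action of $\CC^*$ with weights $1,10,15,6$ on $h,x,y,z$. This gives a $W$-equivariant family $\mathcal Y\to\PP(\h)^\circ=\h^\circ/\CC^*$ with the same properties. The base point of the anticanonical pencil is an equivariant section $o$.

Let $w$ be the $(30/\ell)$-th power of a Coxeter element. The eigenvalues of a Coxeter element are the primitive $30$th roots of unity, and it has an eigenvector in $\h^\circ$ \cite[Ch.~V, \S6]{Bou}. So $\sum_jw^j=0$ on $\Lambda$, and $w$ has an eigenspace $\h_1$ of dimension $8/(\ell-1)$ that meets $\h^\circ$. The invariants of degree prime to $\ell$ vanish on $\h_1$. The remaining $8/(\ell-1)$ generators define a finite, hence surjective, map from $\h_1$ to affine space. Thus the fibres $V$ of $\mathcal Y$ over the $w$-fixed points coming from $\h_1\cap\h^\circ$ include the general surface
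\[ y^2=z^5+x^3+p_0x+q_0\quad(\ell=5),\qquad y^2=x^3+z^5+\textstyle\sum_iq_iz^i\quad(\ell=3). \]
On $V$, the element $w$ multiplies $z$ (resp.\ $x$) by a primitive $\ell$-th root of unity. Its fixed locus consists of finitely many points and the curve $B=\{z=0\}\in|-K_V|$ of genus $1$ (resp.\ $B=\{x=0\}\in|-2K_V|$ of genus $2$). The general curve of that genus arises in this way. So we can choose two such fibres $V,V'$ whose fixed curves satisfy
\begin{equation}\label{hom} \Hom(\Jac B',\Jac B)=0. \end{equation}

\smallskip
{\em Step 2: the family $Y$.} Identify $G=\mathrm{Gal}(E_0/k_0)$ with $\langle w\rangle$. For a quasi-projective complex $G$-variety $Z$, let $Z^a=(Z\times\Spec E_0)/G$ be its twist over $k_0$. Then $\PP(\h)^a$ is the projective space of the $k_0$-vector space $\h^a=(\h\otimes E_0)^G$. The two chosen fixed points are represented by vectors $m_0,m_1\in\h^a$, on which no root vanishes. For $m\in\h^a$ put
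\[ \varphi(u)=m_0+um+u^2m_1. \]
If $r,r'$ are non-proportional roots, then $r(m)$ and $r'(m)$ are independent linear forms in $m$. So for general $m$ the polynomials $r(\varphi(u))$, with $r$ running through the roots up to sign, are pairwise coprime. Fix such an $m$.

Let $U\subset\PP^1$ be the locus where no root vanishes on $\varphi$, and let $Y\to U$ be the pull-back of $\mathcal Y^a$. Then $Y_0=V^a$ and $Y_\infty=V'^a$. A geometric point of $\PP^1\setminus U$ maps to exactly one root hyperplane, and $G$ permutes these hyperplanes freely. This gives (a). Over $E_0$, the generic fibre is a del Pezzo surface of degree $1$ with trivial Galois action on its Picard group. This gives (b).

\smallskip
{\em Step 3: a normed line bundle.} Fix a root $r$. Let $\cR$ be a line bundle on $Y_{E_0}$ that has class $r$ on the fibres and is trivialized along $o$. As $\sum_jw^jr=0$, the bundle $\Nm\cR$ is trivial on the fibres and along $o$, hence trivial. We obtain a normed line bundle $\nu=(\cR,\tau)$ for $E_0/k_0$, normalized to take the value $1$ along $o$.

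Let $\overline Y\to\PP^1$ be a smooth projective compactification of $Y\to U$, and extend $\cR$ to it. The divisor of $\tau$ lies over $\PP^1\setminus U$, so by (a) it is the norm of a divisor lying over the same set. After twisting $\cR$ by that divisor, $\nu$ extends to $\overline Y$. By (a) again, $\nu$ is trivial at all points of $\overline Y\setminus Y$.

Put $F=\CC(B')$ and $K_0=F((a))$. By Lemma \ref{tame} and localization, (c) will hold with $\delta=y'-o(\infty)$ once we show that
\begin{enumerate}[label=(\roman*)]
\item $\nu(y')\neq1$ for some $y'\in V'^a(K_0)$;
\item $\nu$ is trivial on all zero-cycles of $V^a_{K_0}$.
\end{enumerate}

{\em Step 4: the two fibres.} Taking leading coefficients identifies $Q(K_0)$ with $F^*/F^{*\ell}$. Let $\cR_V$ be the line bundle of class $r$ on $V$, and choose a trivialization $\tau_V$ of $\bigotimes_jw^{j*}\cR_V$. It is $G$-invariant, because $G$ acts trivially on the fibre of this bundle at the fixed point $o$. So it descends to $V^a$, where it differs from $\tau$ by a constant. Evaluation at $o$ shows that this constant is a norm. Hence on $V^a$ the values of $\nu$ are those of the invariant units
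\[ f_e=\tau_V\Big(\bigotimes_jw^{j*}e\Big), \]
where $e$ generates $\cR_V$ on a $G$-stable open set. On $V^G$, the map $\tau_V$ trivializes $\cR_V^{\otimes\ell}$. This defines a class $\chi\in H^1(V^G,\mu_\ell)$, represented locally by the restrictions of the $f_e$. The same applies to $V'$ and gives a class $\chi'$.

We claim that $\cR_{V'}|_{B'}$ is nontrivial. By Serre duality, $h^1(r-B')$ equals $h^1(-r)$ if $\ell=5$ and $h^1(-K_{V'}-r)$ if $\ell=3$. Both vanish by Riemann--Roch, since $-r$ is not effective and $-K_{V'}-r$ is the class of a $(-1)$-curve. So a trivialization on $B'$ would lift to a section of $\cR_{V'}$. This is impossible, as $r\neq0$, $r\cdot K_{V'}=0$ and $-K_{V'}$ is ample. Hence $\chi'$ is nonzero on $B'$, and so in $F^*/F^{*\ell}$. The generic point of $B'\subset V'^G$ defines a point $y'\in V'^a(K_0)$, and $\nu(y')$ is this class. This proves (i).

For (ii), let $y$ be a closed point of $V^a_{K_0}$ and put $L=K_0(y)$. Let $\kappa$ be the residue field of the valuation of $L$, and $n$ the ramification index of $L/K_0$. We may assume that $L'=E_0\otimes_{k_0}L$ is a field. Then $y$ is a $G$-equivariant $L'$-point of $V$. Choose $e$ defined at its reduction $\bar y$. Then $\nu(y)$ is represented by the unit $f_e(y)$ of $L$, and the transfer of this unit to $K_0$ has leading coefficient $N_{\kappa/F}(f_e(\bar y))^n$. If $\ell$ divides $n$, we are done.

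Otherwise $L'/L$ is totally ramified, so $\bar y\in V^G(\kappa)$ and $f_e(\bar y)$ represents $\chi(\bar y)$. By (K4), the class $N_{\kappa/F}\,\chi(\bar y)\in F^*/F^{*\ell}$ depends only on the image of $\bar y$ in $CH_0((V^G)_F)$. By (\ref{hom}), this group is generated by complex points, on which $\chi$ is trivial.
\end{proof}

\begin{Thm}\label{odd} Let $\ell$ be a prime. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item the Rost nilpotence principle fails at $\ell$ for some smooth projective threefold, over a field of characteristic $0$, that admits a morphism to a curve with geometrically rational generic fibre;
\item $\ell\leq5$.
\end{enumerate}
For $\ell=3,5$ there is such a threefold $X$ over $k=\CC(a,t)$, rational over $E=k(a^{1/\ell})$, with a non-nilpotent correspondence that vanishes over $E$.
\end{Thm}
\begin{proof} {\em The case $\ell=2$.} This is Theorem \ref{main}, with the fibration given by $u$.

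\smallskip
{\em The cases $\ell=3,5$.} Take $Y\to U$, $K_0$ and $\delta$ from Lemma \ref{pencil}, and let $k=k_0(t)$. Pull $Y_k$ back along the double cover
\[ \psi:\PP^1_k\to\PP^1_k,\qquad\psi(s)=s+t/s, \]
whose involution is $\iota(s)=t/s$. Let $X\to\PP^1_k$ be an $\iota$-equivariant smooth projective compactification. Over $E$, the Chow groups of its generic fibre are pulled back along $\psi$, by Lemma \ref{pencil}(b). So Lemma \ref{gamma} applies and yields $\gamma$ with $\gamma_E=0$. Then $\ell\gamma=0$. Since $X_E$ is rational, $A_0(X_K)$ is also killed by $\ell$, and $\gamma^{\circ n}$ acts on it as $2^{2n-1}(1-\iota)$. It therefore suffices to find $K$ such that $\iota$ acts nontrivially on $A_0(X_K)$.

Take $K=K_0(t)$ and $R=K_0[t]_{(t)}$. Regard $\delta$ as a cycle on the fibre of $X_K$ over $s=\infty$. Then $\iota\delta$ lies over $s=0$. The formula for $\psi$ defines a morphism $(\PP^1\setminus\{0\})_R\to\PP^1_R$, which reduces to the inclusion modulo $t$. Let $\mathcal X$ be the pull-back of $Y_R$ along it, a smooth $R$-scheme. Its generic fibre is an open subset of $X_K$ that misses the fibre over $s=0$, and its special fibre is $(Y\setminus Y_0)_{K_0}$. Restriction followed by specialization \cite[\S20.3]{F},
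\[ CH_0(X_K)\to CH_0(\mathcal X_K)\to CH_0((Y\setminus Y_0)_{K_0}), \]
sends $\delta-\iota\delta$ to $\delta$, which is nonzero. Hence $\iota\delta\neq\delta$, and $\gamma$ is not nilpotent.

\smallskip
{\em The case $\ell\geq7$.} Let $X\to C$ be a fibration as in (a), with generic fibre $Y$. We first show that $Y$ becomes rational over the fixed field $F$ of a pro-$\ell$ Sylow subgroup of the absolute Galois group of $k(C)$. By \cite{I}, $Y_F$ is birational to a relatively minimal conic bundle over a conic, or to a del Pezzo surface of Picard rank $1$. All finite extensions of $F$ have degree prime to $6$. So in the first case the base is $\PP^1$ and there are no singular fibres. The bundle then has a section, since $\mathrm{Br}(\PP^1_F)[2]=0$.

In the second case, an $\ell$-subgroup of the Weyl group of the surface acts without invariants on the orthogonal complement of the canonical class, a lattice of rank $\leq8$. This Weyl group has order dividing $|W(E_8)|=2^{14}\cdot3^5\cdot5^2\cdot7$. If the lattice were nonzero, we would have $\ell=7$ and the rank would be $6$. But $7$ does not divide $|W(E_6)|$. So the surface is a Severi--Brauer surface, and it is $\PP^2_F$.

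Thus $Y$ becomes rational over an extension of $k(C)$ of some finite degree $n$ prime to $\ell$. By transfer, $n$ times the generic point of $Y$ is rationally equivalent to a zero-cycle defined over $k(C)$. As in \cite{BS}, it follows that $n\Delta_X=\Delta_1+\Delta_2$, with $\Delta_1$ supported on $D\times X$ for a divisor $D$, and $\Delta_2$ supported on $X\times C'$ for a curve $C'$.

We finish along the lines of \cite[Lemma~2.8]{D}. By resolution of singularities \cite[Lemma~A.2]{D}, we can write $n\Delta_X=g\circ f$ with $f:M(X)\to P$ and $g:P\to M(X)$. Here $P$ is a finite sum of twists of motives of smooth projective varieties of dimension $\leq2$. In characteristic $0$, every endomorphism of such a motive that is killed by a field extension is nilpotent \cite[Cor.~2.3(b)]{Ku}. So if $\gamma\in\End(M(X))$ is killed by a field extension, then
\[ n^{m+1}\gamma^{\circ m}=g\circ(f\circ\gamma\circ g)^{\circ m}\circ f=0\quad\text{for }m\gg0. \]
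If $\gamma$ is $\ell$-primary, we conclude that $\gamma^{\circ m}=0$.
\end{proof}

\begin{appendices}
\section{An ancillary lemma}

\noindent We record some fields to which Theorem \ref{A} applies.

\begin{Lem}\label{anc} Let $E/k$ be a separable quadratic extension. Some absolute value on $k$ has a unique extension to $E$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $k$ is complete for an absolute value;
\item $k$ is an infinite finitely generated field, or a purely inseparable extension of one.
\end{enumerate}
\end{Lem}
\begin{proof} Case (a) is standard. For (b), absolute values extend uniquely along a purely inseparable extension, and separable extensions descend along it. So we may assume that $k$ is finitely generated. If $k$ is a global field, the Chebotarev theorem provides an inert finite place.

Otherwise $k$ is finite and separable over $k_1(s)$, with $k_1$ infinite and finitely generated, hence Hilbertian \cite[Ch.~13]{FJ}. Write $E=k_1(s)[y]/(P)$, with $P\in k_1[s][y]$ monic in $y$. Choose $s_0\in k_1$ such that $P(s_0,y)$ is irreducible. Then $P$ is irreducible over $k_1((s-s_0))$, so the $(s-s_0)$-adic absolute value has only one extension to $E$. Its restriction to $k$ has the required property.
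\end{proof}
\end{appendices}

\end{document}
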